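\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\pom}{\partial\Omega}
\newcommand{\bom}{\overline\Omega}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Optimal boundary smoothness for the Monge-Amp\`ere equation]
{Optimal boundary smoothness for the Monge-Amp\`ere equation\\ with natural boundary condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how smooth two convex domains must be to guarantee that the solution of $\det D^2u=f$, $Du(\Om)=\Om^*$ is $C^2$ up to the boundary. In the plane the exact condition is that the modulus of continuity $\omega$ of the normals be Dini. In dimensions $n\ge3$ this is not enough, even for $f\equiv1$. The exact condition there is that $\omega$ be Dini and $\int_0(\log\omega(r)/\log r)^2\,dr/r=\infty$. For arbitrary convex domains we bound the Hessian by $C\exp(C\sqrt{|\log d|})$, where $d$ is the distance to the boundary, and show that this order is optimal when $n\ge3$.
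\end{abstract}

\maketitle

\section{Introduction}

We study the smoothness up to the boundary of convex solutions of
\begin{equation}\label{MA}
\det D^2u=f\quad\text{in }\Om
\end{equation}
under the natural boundary condition
\begin{equation}\label{BC}
Du(\Om)=\Om^*.
\end{equation}
Here $\Om,\Om^*\subset\R^n$, $n\ge2$, are bounded convex domains, and $f\in C(\bom)$ is positive with $\int_\Om f=|\Om^*|$. The question is how much smoothness of the two boundaries is needed for $u$ to belong to $C^2(\bom)$.

By Brenier's theorem \cite{Br} the solution exists and is unique up to a constant, and $Du$ is the optimal transport map for the quadratic cost. Caffarelli \cite{C92} proved that $Du$ is H\"older continuous on $\bom$. For uniformly convex domains, global $C^{2,\alpha}$ estimates are due to Delano\"e \cite{De}, Caffarelli \cite{C96} and Urbas \cite{U}. Chen, Liu and Wang \cite{CLW} removed the uniform convexity. For convex $C^{1,1}$ domains they proved that $u\in C^{2,\alpha}(\bom)$ if $f\in C^\alpha$, that $u\in C^2(\bom)$ if $f$ is Dini continuous, and that $u\in W^{2,p}(\Om)$ for all $p<\infty$ if $f$ is continuous. The $C^{2,\alpha}$ estimate was extended to convex $C^{1,\alpha}$ domains in \cite{CLW2} for $n=2$, and by Collins and Tong \cite{CT} for all $n$.

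On arbitrary convex domains, $C^{1,1-\eps}$ and $W^{2,p}$ estimates were obtained by Savin and Yu \cite{SY} for $n=2$ and $f\equiv1$, by Collins and Tong \cite{CT} for Dini continuous $f$, and by Chen, Li and Wang \cite{CLiW} for continuous $f$. Collins, Firester and Tong \cite{CFT} study pointwise $C^{1,1}$ regularity at points where the domains are $C^{1,\alpha}$ close to their tangent cones.

To our knowledge, all previous global $C^2$ results require H\"older continuous normals. The linear theory suggests that Dini continuous normals should suffice. We show that this is true in the plane and false in every higher dimension, and we find the condition that replaces it.

By a \emph{modulus} we mean a continuous, nondecreasing, concave function $\omega$ on $[0,\infty)$ that vanishes only at $0$. A convex domain is $C^{1,\omega}$ if its unit inner normal satisfies $|\nu(x)-\nu(z)|\le C\omega(|x-z|)$. The modulus is \emph{Dini} if $\int_0^1\omega(r)\,dr/r<\infty$. The additional condition is
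\begin{equation}\label{L}
\int_0^{1/2}\Big(\frac{\log\omega(r)}{\log r}\Big)^2\,\frac{dr}{r}=\infty .
\end{equation}
It holds for $r^\alpha$. It fails for $|\log r|^{-N}$, however large $N$ is. For $\exp(-|\log r|^\beta)$ with $0<\beta<1$, it holds exactly when $\beta\ge\frac12$.

\begin{theorem}\label{T1}
Let $\Om$ and $\Om^*$ be bounded convex domains of class $C^{1,\omega}$ and $C^{1,\omega^*}$, and let $f>0$ have modulus of continuity $\omega_f$. Assume that $\varpi=\omega+\omega^*+\omega_f$ is Dini. If $n\ge3$, assume also that at least one of $\omega,\omega^*$ satisfies \eqref{L}. Then the solution of \eqref{MA}, \eqref{BC} belongs to $C^2(\bom)$, and for $x,z\in\bom$ with $r=|x-z|\le1$,
\begin{equation}\label{est}
|D^2u(x)-D^2u(z)|\le C\Big(\int_0^r\frac{\varpi(\rho)}{\rho}\,d\rho+r\int_r^1\frac{\varpi(\rho)}{\rho^2}\,d\rho\Big),
\end{equation}
where $C$ depends only on $n,f,\Om,\Om^*$ and the moduli.
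\end{theorem}

For $\varpi(r)\approx r^\alpha$ we recover the $C^{2,\alpha}$ theorems of \cite{CLW,CT}. The hypotheses on $\omega$ and $\omega^*$ cannot be weakened at all.

\begin{theorem}\label{T2}
Let $\omega,\omega^*$ be moduli. Suppose that either
\begin{itemize}
\item[(i)] $n\ge2$ and one of them is not Dini, or
\item[(ii)] $n\ge3$ and neither of them satisfies \eqref{L}.
\end{itemize}
Then there are bounded convex domains $\Om,\Om^*$ of equal volume, of class $C^{1,\omega}$ and $C^{1,\omega^*}$, for which the solution of \eqref{MA}, \eqref{BC} with $f\equiv1$ is not in $C^{1,1}(\bom)$.
\end{theorem}

The same analysis replaces the $\eps$ in the $C^{1,1-\eps}$ estimate on arbitrary convex domains by an explicit rate. Write $d(x)=\dist(x,\pom)$.

\begin{theorem}\label{T3}
Let $\Om,\Om^*$ be bounded convex domains, and let $f$ be positive and Dini continuous. Then, with $C=C(n,f,\Om,\Om^*)$,
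\begin{equation}\label{sqrt}
|D^2u(x)|\le Ce^{C\sqrt{|\log d(x)|}},\qquad
|Du(x)-Du(z)|\le C|x-z|\,e^{C\sqrt{|\log|x-z||}} .
\end{equation}
Conversely, let $n\ge3$ and let $m\ge0$ be nondecreasing with $\int_1^\infty(m(t)/t)^2dt<\infty$. Then there are convex $C^1$ domains for which the solution with $f\equiv1$ satisfies $\sup_{d(x)=r}|D^2u(x)|\ge e^{m(|\log r|)}$ for all small $r$.
\end{theorem}

In particular, for $n\ge3$ the square root in the Hessian bound cannot be replaced by any function of smaller order (Remark \ref{Rsharp}). We do not claim that \eqref{sqrt} is optimal for $n=2$.

As in \cite{CLW}, obliqueness is the central issue. Let $\nu,\nu^*$ be the unit inner normals of $\Om,\Om^*$.

\begin{lemma}\label{Lobl}
Let $\Om,\Om^*$ be bounded convex domains of class $C^{1,\omega}$ and $C^{1,\omega^*}$, and let $f$ be positive and Dini continuous. Assume that $n=2$, or that one of $\omega,\omega^*$ satisfies \eqref{L}. Then there is $\mu>0$ such that $\nu(x)\cdot\nu^*(Du(x))\ge\mu$ for all $x\in\pom$.
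\end{lemma}

In the examples for Theorem \ref{T2}(ii), the two normals are orthogonal at one point.

Our starting point is the monotonicity formula of Collins and Tong \cite{CT} (see also Yuan \cite{Y} and \cite{CLiW}), which we use with a Gaussian weight. It implies that the sub-level sets change shape with a speed that is square integrable in the logarithm of the scale. This leads to \eqref{sqrt} and to condition \eqref{L}. Square integrability does not keep the shape bounded, however. For that we express the rate of change through a quadratic form, which has a sign by the Brascamp--Lieb inequality in the tangential directions and by a Hardy inequality in the normal direction. The Brascamp--Lieb inequality was used in \cite{CFT} to split homogeneous solutions.

The examples show that every square integrable speed can be attained, up to majorisation. Their tangent cones are half-spaces. Their affine blow-ups are Lorentz cones, and the normalising maps drift slowly to infinity along the group of boosts.

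In \S\ref{S2} we prove the monotonicity formula and the uniform density. In \S\ref{S3} we estimate the shape of the sub-level sets and prove \eqref{sqrt}. Lemma \ref{Lobl} is proved in \S\ref{S4} and Theorem \ref{T1} in \S\ref{S5}. The examples are constructed in \S\ref{S6}.

\section{Uniform density}\label{S2}

In \S\S\ref{S2}--\ref{S5}, $f$ is positive with Dini modulus $\omega_f$. In \S\ref{S2} and \S\ref{S3} the domains are only assumed to be bounded and convex. The constants $c,C>0$ depend only on the data, and $P\approx Q$ means $cQ\le P\le CQ$. Let $v$ be the Legendre transform of $u$, and put
$$u^p(z)=u(z)-u(p)-Du(p)\cdot(z-p).$$
We use two known facts.

\begin{itemize}
\item[(P1)] $Du:\bom\to\overline{\Om^*}$ is a homeomorphism with inverse $Dv$, and both maps are H\"older continuous. For some $\gamma\in(0,1)$,
$$c|z-p|^{1/\gamma}\le u^p(z)\le Cu^z(p)\qquad\forall\,p,z\in\bom,$$
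and the same holds for $v$. See \cite{C92,C96,JS}, and also \cite[Proposition 2.3]{CT} and \cite[\S\S2--3]{CLiW}.
\item[(P2)] $u\in C^2(\Om)$. If $S=\{u^p<h\}\Subset\Om$, and $T$ is a unimodular matrix with $T(S-p)\subset B_{R\sqrt h}$, then $|D^2u(p)|\le C_R\|T\|^2$. This is the interior estimate for Dini continuous $f$ \cite{W,JW}, applied after normalising $S$.
\end{itemize}

The function $v$ solves a problem of the same type, with the Dini continuous right hand side $1/f(Dv)$. Since $u$ and $v$ are convex and Lipschitz, their Hessians are integrable. Hence the vector fields below are continuous up to the boundary and of class $W^{1,1}$, and the divergence theorem applies to them.

Fix a \emph{base point} in $\bom$. After translations we may assume that it is $0$, and that $Du(0)=0$ and $u(0)=v(0)=0$. No constant will depend on the base point unless we say so. We identify $x$ with $y=Du(x)$, so that $dy=f\,dx$, and we write
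\begin{gather*}
A=D^2u(x),\qquad \psi=x\cdot y=u+v,\qquad g=u-v,\qquad w=Ax-y,\\
a=x\cdot Ax,\qquad a^*=y\cdot A^{-1}y,\qquad E=w\cdot A^{-1}w=a+a^*-2\psi .
\end{gather*}
Then $D_xg=-w$, $x\cdot D_x\psi=\psi+a$ and $y\cdot D_y\psi=\psi+a^*$. We have $|a-\psi|=|x\cdot w|\le\sqrt{aE}$, so $\sqrt a\le\sqrt\psi+\sqrt E$, and similarly for $a^*$. Therefore
\begin{equation}\label{aE}
|a-\psi|,\ |a^*-\psi|\le E+\sqrt{\psi E}.
\end{equation}

For $h>0$ let
$$S_h=\{x\in\Om:u<h\},\qquad S_h^*=\{y\in\Om^*:v<h\},\qquad \ell=1+\psi/h.$$
Since $v(y)=u^x(0)$, (P1) and convexity give
\begin{equation}\label{basic}
u\approx v\approx\psi,\qquad x/\ell\in\overline{S_h},\qquad y/\ell\in\overline{S_h^*},\qquad |x|+|y|\le C\ell h^\gamma .
\end{equation}
By concavity, any modulus $\omega$ then satisfies $\omega(|x|+|y|)\le C\ell\,\omega(h^\gamma)$. Also $S_{\lambda h}\subset\lambda S_h$ for $\lambda\ge1$, and likewise for $S_h^*$. Hence, for each fixed $c_1>0$,
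\begin{equation}\label{vol}
|S_h|\approx|S_h^*|\approx\int_\Om e^{-c_1\psi/h}\,dx .
\end{equation}

\begin{lemma}\label{Ldual}
Let $R=|S_h|^{1/n}$. There is a unimodular matrix $T$ with $TS_h\subset B_{CR}$ and $T^{-t}S_h^*\subset B_{Ch/R}$. In particular $|S_h|\le Ch^{n/2}$.
\end{lemma}

\begin{proof}
We first bound the pairing of the two sets, as in \cite[Lemma 2.4]{Wu}. Let $x\in S_h$, $\tilde y\in S_h^*$, $p=Dv(\tilde y)$ and $z=(x+p)/2$. By (P1), the function $k(\lambda)=u^p(p+\lambda(x-p))$ satisfies $\lambda k'\le Ck$. Hence
$$0\le u^p(x)\le Cu^p(z)\le Cu^z(p)\le C\big(u(x)+u(p)-2u(z)\big)\le Ch .$$
Since $u^p(x)=u(x)+v(\tilde y)-x\cdot\tilde y$, we get $|x\cdot\tilde y|\le Ch$. By John's lemma we may choose $T$ so that $TS_h$ lies in $B_{CR}$ and contains a ball of radius $cR$. The second inclusion follows, and \eqref{vol} gives $R\le Ch/R$.
\end{proof}

Write $h=e^{-t}$, and let a dot denote $d/dt$. Define
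$$\av{\Phi}=\av{\Phi}_h=h^{-n/2}\int_\Om\Phi\,e^{-\psi/2h}\,dx,\qquad \Theta=\av{1}.$$
For $\Phi$ independent of $h$ we have $2\frac{d}{dt}\av\Phi=\av{(n-\psi/h)\Phi}$. Apply the divergence theorem to $x\,\Phi e^{-\psi/2h}$ in $\Om$ and to $y\,\Phi e^{-\psi/2h}$ in $\Om^*$. By convexity $x\cdot\nu\le0$ and $y\cdot\nu^*\le0$, so
\begin{align}
\Big\langle n\Phi+x\cdot D_x\Phi-\frac{\psi+a}{2h}\Phi\Big\rangle
&=\mathcal B_h(\Phi):=h^{-n/2}\int_{\pom}\Phi e^{-\psi/2h}|x\cdot\nu|\,dS,\label{Ix}\\
\Big\langle \frac f{f(0)}\Big(n\Phi+y\cdot D_y\Phi-\frac{\psi+a^*}{2h}\Phi\Big)\Big\rangle
&=\mathcal B^*_h(\Phi):=\frac{h^{-n/2}}{f(0)}\int_{\pom^*}\Phi e^{-\psi/2h}|y\cdot\nu^*|\,dS.\label{Iy}
\end{align}
Taking $\Phi=1$ shows that $\av{a+a^*}\le Ch\Theta$. Using this at height $2h$, together with \eqref{vol}, we get for each $k$
\begin{equation}\label{ferr}
\big\langle\ell^k\big(1+(a+a^*)/h\big)\big\rangle\le C_k\Theta .
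\end{equation}
Since $|f/f(0)-1|\le C\ell\,\omega_f(h^\gamma)$, this controls the error made on replacing $f/f(0)$ by $1$ in \eqref{Iy}. Set
$$q(h)=h^{-1}\av E_h+h^{-2}\av{g^2}_h+\mathcal B_h(1)+\mathcal B_h^*(1)+\omega_f(h^\gamma).$$

\begin{lemma}\label{Lmon}
Fix $h_0>0$. Then $\Theta\approx1$ and $|S_h|\approx h^{n/2}$ for $h\le h_0$, and $\int_0^{h_0}q(h)\,dh/h\le C$.
\end{lemma}

\begin{proof}
Adding \eqref{Ix} and \eqref{Iy} with $\Phi=1$ gives the monotonicity formula
$$4\dot\Theta=\frac1{2h}\av E+\mathcal B_h(1)+\mathcal B_h^*(1)+O\big(\omega_f(h^\gamma)\big)\Theta .$$
We have $\Theta\le C$ by Lemma \ref{Ldual}, $\Theta\ge c$ at $h=h_0$, and $\int_0^{h_0}\omega_f(h^\gamma)\,dh/h<\infty$. This proves everything except the integrability of $G=h^{-2}\av{g^2}$.

Use \eqref{Ix} with $\Phi=g^2$. Since $x\cdot D_xg=\psi-a$ and $|g|\le\psi$, \eqref{aE} gives
$$2\frac d{dt}\av{g^2}\ge-2\big\langle\ell\,|g|\,|a-\psi|\big\rangle\ge-\av{g^2}-Ch\av{\ell^3E}.$$
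Thus $2\dot G\ge3G-Ch^{-1}\av E_{2h}$. Since $0\le G\le C$, integration in $t$ finishes the proof.
\end{proof}

Below we meet finitely many weights of the form $\ell^ke^{-c\psi/h}$. We fix $K$ so large that each of them is at most $Ce^{-\psi/(2Kh)}$, and put
\begin{equation}\label{delta}
\delta(t)=q(Kh),\qquad\text{so that}\qquad\int_0^\infty\delta(t)\,dt\le C .
\end{equation}

\section{The shape of sub-level sets}\label{S3}

From now on $h\le1$. Define
$$\Lambda=h^{-1/2}\sup_{S_h^*}|y| .$$
By Lemmas \ref{Ldual} and \ref{Lmon}, the convex sets $TS_h$ and $T^{-t}S_h^*$ lie in $B_{C\sqrt h}$ and contain balls of radius $c\sqrt h$. Hence $c\le\Lambda\approx\|T\|$ and $\|T^{-1}\|\le C\Lambda^{n-1}$. So $S_h$ contains a ball of radius $c\sqrt h/\Lambda$, and $S_h^*$ contains a ball of radius $c\sqrt h\,\Lambda^{1-n}$. Moreover,
\begin{equation}\label{Lam}
|y|\le\ell\Lambda\sqrt h,\qquad \int_{S_h^*}|y|\,dy\ge c\Lambda h^{(n+1)/2},\qquad h^{-1}\av{|y|^2}\approx\Lambda^2 .
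\end{equation}

\subsection{Growth of the eccentricity}

\begin{lemma}\label{Lgrowth}
We have $\log^+\Lambda\le C(1+\sqrt t)$ and $\int_1^\infty(t^{-1}\log^+\Lambda)^2\,dt\le C$.
\end{lemma}

\begin{proof}
Let $H=h^{-1}\av{|y|^2}$. By \eqref{Iy} with $\Phi=|y|^2$, and by \eqref{ferr},
$$2h\dot H=\Big\langle\frac{a^*-\psi}{2h}|y|^2\Big\rangle+\mathcal B_h^*(|y|^2)+O\big(\omega_f(h^\gamma)h\Lambda^2\big).$$
By \eqref{aE}, \eqref{Lam} and the Cauchy--Schwarz inequality, $\dot H\le C(\sqrt\delta+\delta)H$. Hence
$$\log^+\Lambda\le C+C\int_0^t\sqrt\delta .$$
Since $\sqrt\delta\in L^2(0,\infty)$, the two assertions follow from the Cauchy--Schwarz inequality and from Hardy's inequality.
\end{proof}

\begin{proof}[Proof of \eqref{sqrt}]
Take $p\in\Om$ as base point and let $h=\min\{1,\frac12\min_{\pom}u^p\}$. By (P1), $h\ge c\,d(p)^{1/\gamma}$. By (P2), $|D^2u(p)|\le C\Lambda^2$. Lemma \ref{Lgrowth} now gives the first estimate.

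For the second, take $z$ as base point and $h=\min\{1,\psi(x)\}\ge c|x|^{1/\gamma}$. Then $|y|^2\le C\Lambda^2\psi\le C\Lambda^2|x||y|$, so $|y|\le C\Lambda^2|x|$.
\end{proof}

\subsection{The rate of change}

The term of order $\sqrt\delta$ above need not be integrable. We now compute it up to an error of order $\delta$.

\begin{lemma}\label{Laux}
For fixed $c_1>0$, and $K$ in \eqref{delta} large depending on $c_1$,
\begin{gather}
\int_{\pom}e^{-c_1\psi/h}\,dS\le C\Lambda h^{(n-1)/2},\label{area}\\
\int_\Om\tr A\,e^{-c_1\psi/h}\,dx\le C\Lambda^2h^{n/2},\qquad
\int_\Om\frac{g^2}{h^2}\tr A\,e^{-c_1\psi/h}\,dx\le C\delta\Lambda^2h^{n/2}.\label{trace}
\end{gather}
\end{lemma}

\begin{proof}
For $\lambda\ge1$ the convex set $S_{\lambda h}$ has volume at most $C\lambda^nh^{n/2}$ and inradius at least $c\sqrt h/\Lambda$. So its surface area is at most $C\lambda^n\Lambda h^{(n-1)/2}$. Summing over $\lambda=2^j$ gives \eqref{area}.

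For \eqref{trace} we claim that, for $\zeta=1$ and for $\zeta=g/h$,
\begin{equation}\label{trace2}
\int_{S_{\lambda h}}\zeta^2\tr A\le C\lambda^4\Lambda^2\int_{S_{\lambda h}}\big(\zeta^2+h\,D\zeta\cdot A^{-1}D\zeta\big).
\end{equation}
Pass to the variables $Tx/\sqrt h$ and $T^{-t}y/\sqrt h$. The new Hessian $\tilde A$ satisfies $\tr A\le\|T\|^2\tr\tilde A$, so we may assume that $h=1$ and $T=I$. Then $S_\lambda$ contains a ball $B_c(z)$, and $|x|+|y|\le C\lambda$ in $S_\lambda$. For large $C_1$ the field $V=y-C_1\lambda(x-z)$ points inward on $\p S_\lambda$. Therefore $\int_{S_\lambda}\operatorname{div}(\zeta^2V)\le0$, which gives
$$\int_{S_\lambda}\zeta^2\tr A\le C\lambda\int_{S_\lambda}\zeta^2+C\lambda^2\int_{S_\lambda}|\zeta||D\zeta| .$$
Since $|D\zeta|^2\le(\tr A)\,D\zeta\cdot A^{-1}D\zeta$, Young's inequality proves \eqref{trace2}.

Multiply \eqref{trace2}, with $\lambda=2^j$, by $e^{-c_1\lambda/2}$ and sum over $j\ge0$. The weight on the left dominates $ce^{-c_1\psi/h}$, and the weight on the right is at most $Ce^{-c_2\psi/h}$ for some $c_2>0$. For $\zeta=g/h$ we have $h\,D\zeta\cdot A^{-1}D\zeta=E/h$. This gives \eqref{trace}.
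\end{proof}

For a Lipschitz function $\phi$ of $y$, define
$$\mathcal Q(\phi)=h^{-n/2}\int_{\Om^*}\Big(D\phi\cdot(D^2v)^{-1}D\phi-\frac{\phi^2}h\Big)e^{-v/h}\,dy .$$

\begin{lemma}\label{Ldrift}
Let $|\xi|=1$, and let $\phi=\xi\cdot y$ or $\phi=(\xi\cdot y)_+$. Put
$$H_\phi=h^{-1}\av{\phi^2},\qquad\mathcal N(\phi)=h^{-n/2}\int_{\pom}\phi\,(\xi\cdot\nu)\,e^{-v/h}\,dS .$$
Then
\begin{equation}\label{drift}
2\dot H_\phi=-\frac{\mathcal Q(\phi)}{f(0)}-\mathcal N(\phi)+O(\delta\Lambda^2).
\end{equation}
\end{lemma}

\begin{proof}
For $\Phi=\phi^2$ we have $y\cdot D_y\Phi=2\phi^2$ and $x\cdot D_x\Phi=2\phi^2+2\phi\,\xi\cdot w$. Add \eqref{Ix} and \eqref{Iy}. By \eqref{ferr} and \eqref{Lam},
\begin{align*}
4h\dot H_\phi&=-2\av{\phi\,\xi\cdot w}+\frac{\av{E\phi^2}}{2h}+\mathcal B_h(\phi^2)+\mathcal B_h^*(\phi^2)+O\big(\omega_f(h^\gamma)h\Lambda^2\big)\\
&=-2\av{\phi\,\xi\cdot w}+O(\delta h\Lambda^2).
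\end{align*}

In the remaining term we change the weight from $e^{-\psi/2h}$ to $e^{-v/h}$. We have
$$|e^{-\psi/2h}-e^{-v/h}|\le\frac{|g|}{h}e^{-c\psi/h},\qquad|\xi\cdot w|\le\sqrt{E\tr A}.$$
By \eqref{Lam}, \eqref{trace} and the Cauchy--Schwarz inequality, the change costs at most
$$C\Lambda\sqrt h\cdot\sqrt{h\delta}\cdot\Lambda\sqrt\delta=C\delta h\Lambda^2 .$$

Finally $D_xv=Ax$, and $\xi\cdot D_x\phi=D_y\phi\cdot AD_y\phi$ almost everywhere. Integrating by parts in the direction $\xi$, we get
$$\frac1h\int_\Om\phi\,\xi\cdot w\,e^{-v/h}dx=\int_\Om\Big(D_y\phi\cdot AD_y\phi-\frac{\phi^2}h\Big)e^{-v/h}dx+\int_{\pom}\phi\,(\xi\cdot\nu)e^{-v/h}dS .$$
Here $A=(D^2v)^{-1}$. By \eqref{trace}, replacing $dx$ by $dy/f(0)$ in the first integral on the right costs $O(\omega_f(h^\gamma)\Lambda^2h^{n/2})$.
\end{proof}

\begin{lemma}\label{LQ}
Let $\zeta$ be Lipschitz on $\overline{\Om^*}$.
\begin{itemize}
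\item[(i)] $\displaystyle\mathcal Q(\zeta)\ge-Ch^{-n-1}\Big(\int_{\Om^*}\zeta e^{-v/h}dy\Big)^2$.
\item[(ii)] Let $\nu_0$ be a unit vector with $x\cdot\nu_0>0$ in $\Om$. If $\zeta=0$ at the points of $\pom^*$ where $\nu_0\cdot\nu^*>0$, then $\mathcal Q(\zeta)\ge0$.
\end{itemize}
\end{lemma}

\begin{proof}
The Brascamp--Lieb inequality \cite{BL,BoL} states the following. If $V$ is $C^2$ with $D^2V>0$ on a convex domain, then the variance of $\zeta$ under the probability measure proportional to $e^{-V}$ is at most the mean of $D\zeta\cdot(D^2V)^{-1}D\zeta$. Take $V=v/h$ on $\Om^*$. Since $\int_{\Om^*}e^{-v/h}\approx h^{n/2}$, we obtain (i).

For (ii) let $P=\nu_0\cdot Dv+\eps\ge\eps$, so that $(D^2v)^{-1}DP=\nu_0$. Expanding the square of $D\zeta-\zeta DP/P$ with respect to $(D^2v)^{-1}$ gives
$$D\zeta\cdot(D^2v)^{-1}D\zeta\ge\nu_0\cdot D(\zeta^2/P).$$
Moreover,
$$\int_{\Om^*}\nu_0\cdot D\Big(\frac{\zeta^2}P\Big)e^{-v/h}dy
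=\frac1h\int_{\Om^*}\zeta^2\,\frac{P-\eps}{P}\,e^{-v/h}dy-\int_{\pom^*}\frac{\zeta^2}{P}(\nu_0\cdot\nu^*)e^{-v/h}dS .$$
The boundary integral is nonpositive by hypothesis. Let $\eps\to0$.
\end{proof}

\section{Uniform obliqueness}\label{S4}

We now prove Lemma \ref{Lobl}. Let the base point lie on $\pom$, and write $\nu_0=\nu(0)$ and $\nu_0^*=\nu^*(0)$. By continuity and compactness it suffices to prove that $\nu_0\cdot\nu_0^*>0$ at each such point, so the constants in this section may depend on the point.

If $\nu_0\cdot\nu_0^*<0$, then $x=-\eps\nu_0^*$ lies in $\Om$ for small $\eps>0$, and $\psi(x)=-\eps\,\nu_0^*\cdot y<0$. This is impossible. So we suppose that
\begin{equation}\label{orth}
\nu_0\cdot\nu_0^*=0
\end{equation}
and look for a contradiction. We shall use the identity
\begin{equation}\label{mean}
\int_\Om\xi\cdot y\,e^{-u/h}\,dx=h\int_{\pom}\xi\cdot\nu\,e^{-u/h}\,dS .
\end{equation}
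If $\xi\perp\nu_0$ is a unit vector, then $|\xi\cdot\nu|\le C\ell\,\omega(h^\gamma)$ on $\pom$. So \eqref{area} gives, with a constant independent of the base point,
\begin{equation}\label{mean2}
\Big|\int_\Om\xi\cdot y\,e^{-u/h}\,dx\Big|\le C\omega(h^\gamma)\Lambda h^{(n+1)/2}\qquad\text{for }\xi\perp\nu_0 .
\end{equation}

\subsection{High dimensions}

Take $\xi=\nu_0^*$ in \eqref{mean2}. The function $\nu_0^*\cdot y$ is positive in $\Om^*$, and $S_h^*$ contains a ball of radius $c\sqrt h\,\Lambda^{1-n}$. Hence the integral is at least $c\Lambda^{1-n}h^{(n+1)/2}$, and
\begin{equation}\label{ecc}
\Lambda^{-n}\le C\omega(h^\gamma).
\end{equation}
By Lemma \ref{Lgrowth}, $\int_1^\infty\big(t^{-1}\log\omega(e^{-\gamma t})\big)^2dt<\infty$. Thus $\omega$ does not satisfy \eqref{L}. The same argument applied to $v$ shows that $\omega^*$ does not satisfy \eqref{L} either. This proves the lemma when one of the two moduli satisfies \eqref{L}.

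\subsection{Dimension two}

Let $n=2$, and choose coordinates with $\nu_0^*=e_1$ and $\nu_0=e_2$. By \eqref{ecc}, $\Lambda\to\infty$ as $h\to0$. We show, using $\phi=(y_2)_+$ and $\xi=e_2$, that $\Lambda$ is bounded.

First we compare $\Lambda^2$ with $H_\phi$. Fix $N\ge1$ with $\psi\le2Nu$. Since $\nu\cdot e_2>0$ near $0$, \eqref{mean} at height $h/N$ gives
$$\int_\Om y_2e^{-Nu/h}dx\ge-Ce^{-c/h}.$$
As in \eqref{mean2}, $\int_\Om y_1e^{-Nu/h}dx=o(\Lambda h^{3/2})$. Since $y_1>0$, we have $|y|\le y_1-y_2+2\phi$. So by \eqref{Lam},
$$c\Lambda h^{3/2}\le\int_\Om|y|e^{-Nu/h}dx\le2\int_\Om\phi\,e^{-\psi/2h}dx+o(\Lambda h^{3/2})\le Ch^{3/2}H_\phi^{1/2}+o(\Lambda h^{3/2}).$$
Thus $\Lambda^2\approx H_\phi$ for small $h$.

Next we estimate the two terms in \eqref{drift}. Since $\phi\,(e_2\cdot\nu)\ge0$ near $0$, we have $\mathcal N(\phi)\ge-Ce^{-c/h}$. Near $0$ the boundary $\pom^*$ is the graph $y_1=\rho^*(y_2)$ of a convex function with minimum at $0$. At a point of this graph where $e_2\cdot\nu^*>0$ we have $(\rho^*)'<0$, hence $y_2<0$ and $\phi=0$. So Lemma \ref{LQ}(ii) applies to $\chi\phi$, where $\chi$ is a cut-off function equal to $1$ near $0$ and with small support. It follows that
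$$\mathcal Q(\phi)\ge\mathcal Q(\chi\phi)-Ce^{-c/h}\ge-Ce^{-c/h}.$$

Now \eqref{drift} gives $\dot H_\phi\le C(\delta+e^{-c/h})H_\phi$ for large $t$. By \eqref{delta}, $H_\phi$ is bounded, and therefore so is $\Lambda$. This contradiction completes the proof of Lemma \ref{Lobl}.\qed

\section{Proof of Theorem \ref{T1}}\label{S5}

\begin{lemma}\label{LC11}
Assume that $\omega$ and $\omega^*$ are Dini, and that $\nu(x)\cdot\nu^*(Du(x))\ge\mu>0$ on $\pom$. Then $cI\le D^2u\le CI$ in $\Om$, where the constants also depend on $\mu$.
\end{lemma}

\begin{proof}
Take a base point on $\pom$, and let $\eta(t)=\delta(t)+\omega(h^\gamma)+\omega^*(h^\gamma)$. Then $\int_0^\infty\eta\,dt\le C$. We claim that
\begin{equation}\label{gron}
\dot H_\phi\le C\eta\Lambda^2\qquad\text{for }\phi=\xi\cdot y,\ |\xi|=1,\ \text{if }\xi\perp\nu_0\text{ or }\xi=\nu_0^* .
\end{equation}

Let $\xi\perp\nu_0$. By \eqref{Lam} and \eqref{area}, $|\mathcal N(\phi)|\le C\omega(h^\gamma)\Lambda^2$. We have $|e^{-v/h}-e^{-u/h}|\le h^{-1}|g|e^{-c\psi/h}$. Together with \eqref{mean2} this gives
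$$\Big|\int_{\Om^*}\phi\,e^{-v/h}dy\Big|\le C\big(\omega(h^\gamma)+\omega_f(h^\gamma)+\sqrt\delta\,\big)\Lambda h^{(n+1)/2}.$$
By Lemma \ref{LQ}(i), $\mathcal Q(\phi)\ge-C\eta\Lambda^2$.

Let $\xi=\nu_0^*$, and put $\zeta=\dist(y,\pom^*)$. Almost everywhere, $D\zeta(y)=\nu^*(\hat y)$ for a point $\hat y\in\pom^*$ with $|\hat y|\le2|y|$. Since $\zeta(0)=0$, it follows that
$$|D\zeta-D\phi|\le C\ell\,\omega^*(h^\gamma),\qquad|\zeta-\phi|\le C\ell\,\omega^*(h^\gamma)|y| .$$
By \eqref{Lam} and \eqref{trace}, $|\mathcal Q(\phi)-\mathcal Q(\zeta)|\le C\eta\Lambda^2$. By Lemma \ref{LQ}(ii), $\mathcal Q(\zeta)\ge0$. Since $\zeta=0$ on $\pom^*=Du(\pom)$, \eqref{area} also gives $|\mathcal N(\phi)|\le C\eta\Lambda^2$.

In both cases \eqref{gron} follows from \eqref{drift}. Let $H$ be the sum of the $H_\phi$ over an orthonormal basis of $\nu_0^\perp$ and the vector $\nu_0^*$. By obliqueness these $n$ vectors form a basis with determinant at least $\mu$ in absolute value. So $H\approx\Lambda^2$ and $\dot H\le C\eta H$. Hence $\Lambda\le C$, and $\|T\|+\|T^{-1}\|\le C$ for all $h\le1$.

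Taking $h=\min\{1,\psi\}$ in \eqref{basic}, we get $|x|^2+|y|^2\le C\psi\le C|x||y|$. In the original coordinates this says that
$$u^z(x)\approx|x-z|^2,\qquad|Du(x)-Du(z)|\le C|x-z|\qquad\forall\,z\in\pom,\ x\in\bom .$$

Now let $p\in\Om$ and $d=d(p)$. By (P1), $h:=\frac12\min_{\pom}u^p\approx d^2$. Since $|Du-Du(p)|\le Cd$ in $B_d(p)$, the convex set $\{u^p<h\}$ contains $B_{cd}(p)$. Its volume is at most $Cd^n$, so it lies in $B_{Cd}(p)$. By (P2), $D^2u(p)\le CI$. The lower bound follows from the equation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By Lemmas \ref{Lobl} and \ref{LC11}, $cI\le D^2u\le CI$. The rest is a perturbation argument, which adapts the reflection in \cite[\S6]{CLW} and the iteration in \cite{JW}.

\emph{Step 1: comparison functions.} Take a base point on $\pom$. By obliqueness, a unimodular change of coordinates with bounded norm makes $\nu_0=\nu_0^*=e_n$. Write $x=(\hat x,x_n)$. For small $r$ let
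$$\eps=C_1r\varpi(r),\qquad U_r(x)=u(\hat x,\eps+|x_n|)\quad\text{for }x\in B_r ,$$
where $C_1$ is so large that these points lie in $\Om$. Since $u_n>0$ in $\Om$, the function $U_r$ is convex. Off the plane $\{x_n=0\}$ it is $C^2$ and satisfies $|\det D^2U_r-f(0)|\le C\varpi(r)$. On $\pom\cap B_{2r}$ we have $u_n\le Cr\omega^*(r)$. Hence
$$0<u_n(\hat x,\eps)\le Cr\varpi(r).$$
For a small $c_0$, the set $D=\{U_r<c_0r^2\}$ satisfies $B_{2cr}\subset D\Subset B_r$.

Let $W$ be the convex solution of $\det D^2W=f(0)$ in $D$ with $W=c_0r^2$ on $\p D$. It is even in $x_n$ and smooth in $D$. By the interior estimates of Pogorelov and Calabi (see \cite{F}),
\begin{equation}\label{West}
D^2W\ge cI,\qquad|D^jW|\le C_jr^{2-j}\quad(j\ge2)\qquad\text{in }B_{cr}.
\end{equation}
Let $\beta=C_2\varpi(r)$ with $C_2$ large. We claim that in $D$
$$(1+\beta)(W-c_0r^2)+\beta r(|x_n|-r)\le U_r-c_0r^2\le(1-\beta)(W-c_0r^2).$$
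Both inequalities hold on $\p D$. Suppose that in one of them the left side minus the right side has a positive maximum in $D$. Off the plane this is excluded by comparing the determinants of the Hessians. On the plane it is excluded because the derivative of the difference in the direction $e_n$ is positive: it equals $\beta r-u_n(\hat x,\eps)$ in the first case and $u_n(\hat x,\eps)$ in the second. This proves the claim.

Thus $|U_r-W|\le Cr^2\varpi(r)$ in $D$. Moreover $|U_r-u|\le Cr^2\varpi(r)$ in $\Om\cap B_r$, and $|U_r-U_{r/2}|\le Cr^2\varpi(r)$ in $B_{r/2}$.

At an interior point $p$, and for $r\le d(p)$, we make the same construction with $u^p$ in place of $U_r$ and without reflection.

\emph{Step 2: iteration.} Fix $p\in\bom$, a nearest point $z\in\pom$, and $r_k=2^{-k}r_0$ with $r_0$ small. Let $C_3$ be large. As long as $r_k\ge C_3d(p)$, let $W_k$ be the function constructed at $z$ with radius $r_k$. Afterwards, let $W_k$ be the function constructed at $p$ with radius $r_k/C_3$. In each case we return to the original coordinates and add back the supporting plane.

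For a smaller $c$, Step 1 shows that $W_k$ satisfies \eqref{West} in $B_{cr_k}(p)$ with $r=r_k$, and that
$$|u-W_k|\le Cr_k^2\varpi(r_k)\ \text{ in }\Om\cap B_{cr_k}(p),\qquad|W_k-W_{k+1}|\le Cr_k^2\varpi(r_k)\ \text{ in }B_{cr_k}(p).$$
At the index where the construction changes, the ball $B_{cr_k}(p)$ lies in $\Om$, so the second estimate follows from the first.

The difference $W_k-W_{k+1}$ solves a linear uniformly elliptic equation whose coefficients are smooth at scale $r_k$. The right hand side is a constant of size $O(\varpi(r_k))$. Hence
$$|D^j(W_k-W_{k+1})|\le Cr_k^{2-j}\varpi(r_k)\quad\text{in }B_{cr_k/2}(p),\qquad0\le j\le3 .$$
So the second order Taylor polynomials $P_k$ of $W_k$ at $p$ converge to a polynomial $P^p$, and in $B_{cr_k/2}(p)$
$$|P_k-P^p|\le Cr_k^2\sum_{i\ge k}\varpi(r_i),\qquad|D^3W_k|\le C+C\sum_{i<k}\frac{\varpi(r_i)}{r_i}.$$

Let $\hat\varpi(r)$ be the expression in parentheses in \eqref{est}. By concavity $\hat\varpi(r)\ge\varpi(r)\ge cr$. We have shown that $|u-P^p|\le Cr^2\hat\varpi(r)$ in $\Om\cap B_r(p)$ for all small $r$ and all $p\in\bom$.

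If $|p-p'|=r$, compare $P^p$ and $P^{p'}$ on a ball of radius $cr$ contained in $\Om\cap B_r(p)$. This gives $|D^2P^p-D^2P^{p'}|\le C\hat\varpi(r)$. Since $D^2P^p=D^2u(p)$ for $p\in\Om$, the theorem follows.
\end{proof}

\begin{remark}
Condition \eqref{L} was used only to prove obliqueness. Conversely, if $Du$ is Lipschitz then $\Lambda$ is bounded, and \eqref{ecc} rules out \eqref{orth}. So in every dimension, for a given pair of convex domains with Dini continuous normals and a positive Dini continuous $f$, the solution is in $C^2(\bom)$ if and only if $\nu\cdot\nu^*(Du)>0$ on $\pom$.
\end{remark}

\section{Counterexamples}\label{S6}

\subsection{Failure of obliqueness}

\begin{proposition}\label{Pex}
Let $n\ge3$, and let $m\ge0$ be nondecreasing with $\int_1^\infty(m(t)/t)^2dt<\infty$. There are bounded convex $C^1$ domains $\Om,\Om^*$ and a convex solution $u$ of \eqref{MA}, \eqref{BC} with $f\equiv1$ such that:
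\begin{itemize}
\item[(a)] $0\in\pom$, $Du(0)=0$, $\nu(0)=e_1$ and $\nu^*(0)=e_2$;
\item[(b)] each of $\nu,\nu^*$ differs by at most $Ce^{-m(|\log r|)}$ between points at small distance $r$;
\item[(c)] $\sup_{d(x)=r}|D^2u(x)|\ge e^{m(|\log r|)}$ for all small $r$.
\end{itemize}
\end{proposition}

This contains the second part of Theorem \ref{T3}. It also gives Theorem \ref{T2}(ii), on taking
$$m(t)=\log^+\big(1/\omega(e^{-t})\big)+\log^+\big(1/\omega^*(e^{-t})\big).$$

We first construct an exact local solution $u$, and then choose $\Om$ so that both $\Om$ and $Du(\Om)$ are convex. The notation below is independent of the earlier sections.

\begin{proof}
\emph{Step 1: the scales.} Define
$$\sigma(t)=\int_1^\infty\frac{16m(\tau)+2\tau^{1/4}}{(t+\tau)^2}\,d\tau,\qquad s(t)=\int_0^t\sigma,\qquad\eps(t)=\int_t^\infty\sigma^2 .$$
The function $\sigma$ is holomorphic for $\operatorname{Re}t>-1$, and it is positive and decreasing on $[0,\infty)$. By Hilbert's inequality it belongs to $L^2(0,\infty)$. So $\sigma$ and $\eps$ tend to $0$, and $s$ is concave with $s(t)=o(t)$. Integrating only over $\tau\ge t$ gives
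\begin{equation}\label{slow}
s(t)\ge t\sigma(t)\ge8m(t)+t^{1/4}\qquad(t\ge1).
\end{equation}
From now on $\tau\to\infty$, and $\sigma$ without an argument means $\sigma(\tau)$. For complex $|\lambda|\le3$ we have $|\sigma'(\tau+\lambda)|\le C\sigma/\tau$, which is $o(\sigma^2)$ by \eqref{slow}. Hence
\begin{equation}\label{freeze}
\begin{gathered}
\sigma(\tau+\lambda)=\sigma+o(\sigma^2),\qquad s(\tau+\lambda)=s(\tau)+\sigma\lambda+o(\sigma^2),\\
\eps(\tau+\lambda)=\eps(\tau)-\sigma^2\lambda+o(\sigma^2).
\end{gathered}
\end{equation}

Write $x=(x',x'')$ with $x'=(x_1,x_2)$, and put
$$J=\operatorname{diag}(1,-1,0,\dots,0),\qquad L_t=\exp\big(tI+s(t)J\big).$$
For small $x'\ne0$ there is a unique large $t=t(x)$ with $|(L_tx)'|=1$. Let $\theta=\theta(x)=(L_tx)'\in S^1$.

\emph{Step 2: the solution.} We solve $\det D^2u=1$ with the Cauchy data
\begin{equation}\label{data}
u=e^{-2t}\Big(\frac12+2\sigma(t)\theta_1\theta_2(\theta_1^2-\theta_2^2)\Big)+\frac12\sum_{3\le i<n}x_i^2,\qquad u_n=0\qquad\text{on }\{x_n=0\}.
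\end{equation}
The last sum splits off, so this is a problem in the three variables $x_1,x_2,x_n$. At scale $\tau$ we use
$$X=L_\tau x,\qquad u_\tau(X)=e^{2\tau}u(x),\qquad Y=Du_\tau(X)=\exp\big(\tau I-s(\tau)J\big)Du(x).$$
This change preserves the equation. The function $\lambda=t-\tau$ of $X'$ is the solution of
$$\lambda=-\tfrac12\log\big(e^{2\Delta}X_1^2+e^{-2\Delta}X_2^2\big),\qquad\Delta=s(\tau+\lambda)-s(\tau),$$
and $\theta=(e^{\lambda+\Delta}X_1,e^{\lambda-\Delta}X_2)$.

Define the \emph{model} quantities by replacing $\Delta$ with $\sigma\lambda$, and $\sigma(\tau+\lambda)$ with $\sigma$. They are holomorphic in $(X',\sigma)$ for small $\sigma$ and for $X'$ in a fixed complex neighbourhood of the annulus $\frac18\le|X'|\le8$. By \eqref{freeze} and the contraction principle, the true quantities are holomorphic in the same neighbourhood and differ from the model ones by $o(\sigma^2)$. For $\sigma=0$ the model datum is $\frac12|X|^2$.

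We use the Cauchy--Kovalevskaya theorem in the form given by the method of majorants. There is $\kappa\in(0,1)$ with the following property. For every holomorphic datum that is uniformly close enough to $\frac12|X|^2$ in the above neighbourhood, the power series solution converges and is uniformly bounded in a fixed complex neighbourhood of
$$\mathcal R=\{\tfrac14\le|X'|\le4,\ |X''|\le\kappa\}.$$
The solution depends holomorphically on any holomorphic parameter in the datum, since its coefficients do. By Cauchy's estimate along complex lines, it is also a Lipschitz function of the datum in the supremum norms.

We thus obtain $u_\tau$ on $\mathcal R$ for all large $\tau$. By uniqueness these functions fit together into one analytic solution $u$ on the union of the sets $L_\tau^{-1}\mathcal R$. If $u^\sigma$ is the solution with the model datum, then
\begin{equation}\label{uexp}
u_\tau=u^\sigma+o(\sigma^2),\qquad u^\sigma=\tfrac12|X|^2+\sigma\varphi+O(\sigma^2)
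\end{equation}
for some function $\varphi$. Here and below, the error terms are measured in $C^k$ for every $k$.

The model datum is multiplied by $e^{2\rho}$ under $X\mapsto e^{\rho(I+\sigma J)}X$. By uniqueness the same is true of $u^\sigma$. So, for small $\rho$,
\begin{equation}\label{self}
Du^\sigma\big(e^{\rho(I+\sigma J)}X\big)=e^{\rho(I-\sigma J)}Du^\sigma(X).
\end{equation}
In the model, $e^{-2\lambda}=|X'|^2-2\sigma(X_1^2-X_2^2)\log|X'|+O(\sigma^2)$. Hence on $\{X''=0\}$
$$\varphi=(X_1^2-X_2^2)\Big(\frac{2X_1X_2}{|X'|^2}-\log|X'|\Big),$$
and in particular
\begin{equation}\label{phi}
\p_2\varphi(e_1)=2,\qquad\p_1\varphi(e_2)=-2 .
\end{equation}

\emph{Step 3: the defining functions.} Let $Q_b(X)=X_1X_2-b|X''|^2$ and $b_0=32/\kappa^2$. Let $\mathcal K$ be the Lorentz cone $\{Q_{b_0}\ge0,\ X_1,X_2\ge0\}$. Its part over the annulus $\frac14\le|X'|\le4$ lies in $\{|X''|\le\kappa/2\}$. For a large constant $N$, to be fixed below, put
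$$F(x)=x_1x_2-\big(b_0+N\eps(t)\big)|x''|^2+\sigma(t)e^{-2t}(\theta_1^2-\theta_2^2).$$
Let $F_\tau(X)=e^{2\tau}F(x)$ and $F_\tau^*=F_\tau\circ(Du_\tau)^{-1}$. The latter is defined on a set slightly smaller than $\mathcal R$. With $b=b_0+N\eps(\tau)$, which tends to $b_0$, \eqref{freeze} and \eqref{uexp} give
\begin{equation}\label{Fexp}
\begin{aligned}
F_\tau&=Q_b+\sigma G_\sigma-N\sigma^2|X''|^2\log|X'|+o(\sigma^2),\\
F_\tau^*&=Q_b+\sigma G^*_{\sigma,b}-N\sigma^2|Y''|^2\log|Y'|+o(\sigma^2).
\end{aligned}
\end{equation}
Here $G_\sigma$ is the model version of $e^{-2\lambda}(\theta_1^2-\theta_2^2)$, and $G^*_{\sigma,b}$ is defined by
$$(Q_b+\sigma G_\sigma)\circ(Du^\sigma)^{-1}=Q_b+\sigma G^*_{\sigma,b}.$$
Both are smooth in all their arguments, including at $\sigma=0$.

The quadratic form $Q_b$ is homogeneous and invariant under $e^{\rho J}$. Together with \eqref{self}, this gives
\begin{equation}\label{Gself}
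(X+\sigma JX)\cdot DG_\sigma=2G_\sigma,\qquad(Y-\sigma JY)\cdot DG^*_{\sigma,b}=2G^*_{\sigma,b}.
\end{equation}
So the limits
$$G=G_0=X_1^2-X_2^2,\qquad G^*=G^*_{0,b_0}=G-DQ_{b_0}\cdot D\varphi$$
are homogeneous of degree two. They do not depend on $N$. By \eqref{phi},
\begin{equation}\label{signs}
G(e_1)=G^*(e_2)=1,\qquad G(e_2)=G^*(e_1)=-1 .
\end{equation}

From \eqref{Fexp} and \eqref{Gself} we get
\begin{equation}\label{Euler}
\begin{aligned}
X\cdot DF_\tau-2F_\tau&=-\sigma^2\big(V+o(1)\big),&\quad V&=2|X'|^2+N|X''|^2,\\
Y\cdot DF^*_\tau-2F^*_\tau&=-\sigma^2\big(V^*+o(1)\big),&\quad V^*&=-JY\cdot DG^*+N|Y''|^2 .
\end{aligned}
\end{equation}
On $\p\mathcal K$, the vector $Y''$ vanishes only on the rays through $e_1$ and $e_2$. By homogeneity and \eqref{signs}, $-JY\cdot DG^*=2$ at both $e_1$ and $e_2$. We can therefore fix $N$ so large that $V^*$, like $V$, is positive on $\p\mathcal K\setminus\{0\}$.

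\emph{Step 4: curvature.} We claim that for large $\tau$ the Hessian of $F_\tau$ is negative definite on the tangent planes of $\{F_\tau=0\}$ near $\p\mathcal K\cap\{\frac12\le|X'|\le2\}$, and that the same holds for $F_\tau^*$.

Write $F$ for $F_\tau$, and let $W=X\cdot DF-2F$. Then $D^2F\,X=DF+DW$, and $X\cdot DF=W$ on $\{F=0\}$. So the vector
$$Z=X-W\,\frac{DF}{|DF|^2}$$
is tangential. For tangential unit vectors $\xi$, \eqref{Euler} and the homogeneity of $V$ give
$$D^2F(Z,\xi)=O(\sigma^2),\qquad D^2F(Z,Z)=X\cdot DW-W+O(\sigma^4)=-\sigma^2\big(V+o(1)\big).$$
The form $Q_{b_0}$ has signature $(1,n-1)$. On a tangent plane of $\p\mathcal K$ it is therefore negative semidefinite, with kernel spanned by $X$. Since $F\to Q_{b_0}$ in $C^2$, we have $D^2F(\xi,\xi)\le-c$ for tangential unit vectors $\xi\perp Z$. As $\sigma^4=o(\sigma^2)$, the claim follows. The proof for $F^*_\tau$ is identical.

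\emph{Step 5: the domains.} For large $\tau_1$ let
$$\Om_1=\{x:\ t(x)>\tau_1,\ \theta_1+\theta_2>0,\ F(x)>0,\ |L_{\tau_1}x|<1\}.$$
At scale $\tau=t(x)$, the inequality $F>0$ reads $\theta_1\theta_2+\sigma(\theta_1^2-\theta_2^2)>b|X''|^2$. So $\Om_1$ is connected, and $\overline{\Om_1}\setminus\{0\}$ lies in the domain of $u$. Apart from $0$, its boundary consists of a part of $\{F=0\}$ and a part of the ellipsoid $\{|L_{\tau_1}x|=1\}$, which meet transversally along a compact edge.

Both parts have positive definite second fundamental form, in the variable $x$ and also in the local variable $y=Du(x)$. For the first part this is Step 4. For the second it holds because $Du_{\tau_1}$ is close to the identity in $C^2$.

We round off the edge as follows. For large $M$, the functions
$$\rho_1=e^{-MF}-1,\qquad\rho_2=e^{M(|L_{\tau_1}x|^2-1)}-1$$
are convex near the edge, both in $x$ and in $y$. Replace $\max\{\rho_1,\rho_2\}$ by a regularised maximum. This is a smooth convex function of $(\rho_1,\rho_2)$, nondecreasing in each argument, that equals the maximum outside a thin neighbourhood of the diagonal. We obtain a domain $\Om$ that equals $\Om_1$ away from the edge. Its boundary is smooth away from $0$, and is locally convex there in both variables.

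Consider a point of $\bom\setminus\{0\}$ at its own scale $\tau=t(x)$. Then $X$ and $Y$ are within $o(1)$ of $\mathcal K\cap\{|X'|=1\}$. Near $e_2$, the inequality $F_\tau\ge0$ and $G(e_2)=-1$ force $X_1>0$. Away from $e_2$ we have $X_1\ge c$. So $x_1>0$ on $\bom\setminus\{0\}$. In the same way, $G^*(e_1)=-1$ gives $y_2>0$ there.

For each $\beta>0$ the compact set $\bom\cap\{x_1\ge\beta\}$ is locally convex. By the Tietze--Nakajima theorem its components are convex. Any two points of $\Om$ lie in one such component when $\beta$ is small, so $\Om$ is convex.

By \eqref{uexp}, $D^2u>0$ on $\bom\setminus\{0\}$. Also $Du(x)\to0$ as $x\to0$. Hence $u$ is convex, and $Du$ is a homeomorphism of $\bom$ onto the closure of $\Om^*:=Du(\Om)$. The preceding argument, with $y_2$ in place of $x_1$, shows that $\Om^*$ is convex. Thus $u$ solves \eqref{MA}, \eqref{BC} with $f\equiv1$.

\emph{Step 6: the normals.} Consider a boundary point with $\tau=t(x)$ large. The normal $\nu$ has the direction of $e^{s(\tau)J}DF_\tau$, and $\nu^*$ has the direction of $e^{-s(\tau)J}DF_\tau^*$. By \eqref{Fexp}, on $\{F_\tau=0\}$
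$$X_1\p_1F_\tau=b|X''|^2+\sigma\big(X_1\p_1G-G+o(1)\big).$$
At $e_1$ we have $X_1\p_1G-G=1$, so $\p_1F_\tau\ge c\sigma$ near $e_1$. Away from $e_1$ we have $\p_1F_\tau=X_2+o(1)\ge c$. Similarly, $G^*(e_2)=1$ gives $\p_2F_\tau^*\ge c\sigma$. By \eqref{slow},
\begin{equation}\label{normal}
|\nu-e_1|+|\nu^*-e_2|\le C\sigma^{-1}e^{-s(\tau)}\le Ce^{-s(\tau)/2}.
\end{equation}
So both domains are $C^1$, and (a) holds.

For (b), take two points of $\pom$, or of $\pom^*$, at a small distance $r$, with parameters $\tau\le\tilde\tau\le\infty$. The boundaries are smooth away from $0$, so we may assume that $\tau$ is large.

If $r\ge e^{-4\tau}$, then by \eqref{normal} and the concavity of $s$ the normals differ by at most $Ce^{-s(|\log r|)/8}$. If $r<e^{-4\tau}$, then at scale $\tau$ the two points are at distance at most $e^{2\tau}r\le e^{-2\tau}$. So \eqref{Fexp} applies to both, and the normals differ by at most $Ce^{2s(\tau)}e^{2\tau}r\le Cr^{1/4}$. Since $8m\le s$ and $s(t)=o(t)$, (b) follows.

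For (c), let $x_\tau=L_\tau^{-1}(e_1+e_2)$. The distance $r=d(x_\tau)$ is continuous in $\tau$, tends to $0$, and is at least $e^{-2\tau}$ for large $\tau$. By \eqref{uexp} and concavity,
$$u_{11}(x_\tau)\ge\tfrac12e^{2s(\tau)}\ge\tfrac12e^{s(|\log r|)}\ge e^{m(|\log r|)} .\qedhere$$
\end{proof}

\begin{remark}\label{Rsharp}
Let $k(t)=o(\sqrt t)$ be any positive function. Choose $t_j\ge j^6$ with $k(t_j)\le j^{-3}\sqrt{t_j}$, and put $m=\sum_jj^{-2}\sqrt{t_j}\,\chi_{[t_j,\infty)}$. Then $m(t)/t\in L^2(1,\infty)$ and $m(t_j)\ge j\max\{1,k(t_j)\}$. So the corresponding solution satisfies no bound of the form $|D^2u|\le C\exp\big(Ck(|\log d|)\big)$.
\end{remark}

\subsection{Necessity of the Dini condition}

We prove Theorem \ref{T2}(i). The mechanism is the known failure of the Hopf lemma in convex domains that are not Dini \cite{AN}, and we include the short argument. When $f\equiv1$, the map $Du$ is Lipschitz if and only if $Dv$ is. So we may assume that $\omega$ is not Dini.

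Write $x=(\hat x,x_n)$ and $\rho(r)=\int_0^r\omega$. Let $\Om$ be a convex $C^{1,\omega}$ domain of revolution about the $x_n$-axis that coincides with $\{x_n>\rho(|\hat x|)\}$ near $0$. Let $\Om^*$ be a smooth convex domain of revolution, of the same volume, that coincides with $\{y_n>0\}$ near $0$. By symmetry and monotonicity, $Du(0)=0$. Hence $u_n=0$ on $\pom$ near $0$.

Suppose that $Du$ is Lipschitz. Then $cI\le D^2u\le CI$. The operator $\mathcal L=u^{ij}\p_{ij}$, where $(u^{ij})=(D^2u)^{-1}$, is uniformly elliptic, and $\mathcal Lu_n=\mathcal Lx_n=0$. For small $r$ let
$$M(r)=\sup_{\Om\cap B_r}\frac{u_n}{x_n}.$$
Then $c\le M(r)\le C$, where the lower bound follows from $u_{nn}\ge c$ on the axis.

The function $w=M(r)x_n-u_n$ is a nonnegative solution in $\Om\cap B_r$, and $w=M(r)x_n$ on $\pom\cap B_r$. Put $k=M(r)\rho(r/4)$. The function $\min\{w,k\}$, extended by $k$ outside $\Om$, is a supersolution of a uniformly elliptic equation in $B_r\cap\{|\hat x|>r/4\}$. The weak Harnack inequality, followed by the interior Harnack inequality \cite{CC}, gives
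$$w\ge ck\quad\text{on }\{|\hat x|\le r/4,\ r/8\le x_n\le3r/8\}.$$

Let $p=(\hat p,r/4)$ with $|\hat p|\le r/8$. On the annulus $r/8<|x-p|<r/4$ consider
$$\beta=\big(4|x-p|/r\big)^{-N}-1,$$
with $N$ so large that $\mathcal L\beta\ge0$. We have $0\le\beta\le Cx_n/r$ on the annulus. Since $k\le M(r)r$, it follows that $w\ge ck\beta$ on the boundary of the part of the annulus inside $\Om$, and hence throughout that part. On the vertical segment below $p$ we have $\beta\ge cx_n/r$.

Therefore $w\ge ckx_n/r$ in $\Om\cap B_{r/8}$. Since $\rho(r/4)\ge(r/8)\,\omega(r/8)$, this gives
$$M(r/8)\le\big(1-c\,\omega(r/8)\big)M(r).$$
As $\sum_j\omega(8^{-j}r)=\infty$, we conclude that $M(r)\to0$. This contradicts $M\ge c$, and completes the proof of Theorem \ref{T2}.\qed

\begin{thebibliography}{99}

\bibitem{AN} D. E. Apushkinskaya and A. I. Nazarov, \emph{A counterexample to the Hopf--Oleinik lemma (elliptic case)}, Anal. PDE 9 (2016), 439--458.

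\bibitem{BoL} S. G. Bobkov and M. Ledoux, \emph{From Brunn--Minkowski to Brascamp--Lieb and to logarithmic Sobolev inequalities}, Geom. Funct. Anal. 10 (2000), 1028--1052.

\bibitem{BL} H. J. Brascamp and E. H. Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. 22 (1976), 366--389.

\bibitem{Br} Y. Brenier, \emph{Polar factorization and monotone rearrangement of vector-valued functions}, Comm. Pure Appl. Math. 44 (1991), 375--417.

\bibitem{C92} L. A. Caffarelli, \emph{Boundary regularity of maps with convex potentials}, Comm. Pure Appl. Math. 45 (1992), 1141--1151.

\bibitem{C96} L. A. Caffarelli, \emph{Boundary regularity of maps with convex potentials II}, Ann. of Math. 144 (1996), 453--496.

\bibitem{CC} L. A. Caffarelli and X. Cabr\'e, \emph{Fully nonlinear elliptic equations}, Amer. Math. Soc., 1995.

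\bibitem{CLiW} S. Chen, Y. Li and X. Wang, \emph{Global $W^{2,p}$ regularity in optimal transport}, arXiv:2607.24666.

\bibitem{CLW} S. Chen, J. Liu and X.-J. Wang, \emph{Global regularity for the Monge-Amp\`ere equation with natural boundary condition}, Ann. of Math. 194 (2021), 745--793.

\bibitem{CLW2} S. Chen, J. Liu and X.-J. Wang, \emph{Boundary regularity for the second boundary-value problem of Monge-Amp\`ere equations in dimension two}, preprint, 2018.

\bibitem{CFT} T. C. Collins, B. Firester and F. Tong, \emph{Optimal regularity of optimal transport and degenerations of convex cones}, arXiv:2609.37847.

\bibitem{CT} T. C. Collins and F. Tong, \emph{Boundary regularity of optimal transport maps on convex domains}, Acta Math., to appear; arXiv:2507.05395.

\bibitem{De} P. Delano\"e, \emph{Classical solvability in dimension two of the second boundary-value problem associated with the Monge-Amp\`ere operator}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 8 (1991), 443--457.

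\bibitem{F} A. Figalli, \emph{The Monge-Amp\`ere equation and its applications}, European Math. Soc., 2017.

\bibitem{JS} Y. Jhaveri and O. Savin, \emph{On the regularity of optimal transports between degenerate densities}, Arch. Ration. Mech. Anal. 245 (2022), 819--861.

\bibitem{JW} H.-Y. Jian and X.-J. Wang, \emph{Continuity estimates for the Monge-Amp\`ere equation}, SIAM J. Math. Anal. 39 (2007), 608--626.

\bibitem{SY} O. Savin and H. Yu, \emph{Regularity of optimal transport between planar convex domains}, Duke Math. J. 169 (2020), 1305--1327.

\bibitem{U} J. Urbas, \emph{On the second boundary value problem for equations of Monge-Amp\`ere type}, J. Reine Angew. Math. 487 (1997), 115--124.

\bibitem{W} X.-J. Wang, \emph{Remarks on the regularity of Monge-Amp\`ere equations}, Proc. Int. Conf. on Nonlinear PDE (Hangzhou, 1992), 257--263.

\bibitem{Wu} X. Wu, \emph{Sharp global Hessian estimates in optimal transport}, arXiv:2612.31195.

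\bibitem{Y} Y. Yuan, \emph{A monotonicity approach to Pogorelov's Hessian estimates for Monge-Amp\`ere equation}, Math. Eng. 5 (2023).

\end{thebibliography}

\end{document}
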